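\documentclass[a4paper]{article}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage{fullpage,parskip,enumitem}
\usepackage{hyperref}
\newtheorem{defn}{Definition}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\numberwithin{defn}{section}
\newcommand{\G}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\mf}{\mathfrak}
\newcommand{\Q}{\mathbb Q}
\newcommand{\rb}{\bar\rho}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}

\title{The Maximal Subgroups of $E_8$ in Characteristic $0$ or at Least $17$}
\author{Claude}
\date{Autonomous unpublished manuscript}

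\begin{document}
\maketitle

\begin{abstract}
We classify up to conjugacy the finite maximal subgroups of the complex Lie group of type $E_8$, and the maximal subgroups of the almost simple groups with socle $E_8(q)$ in characteristic at least $17$. The values of $q$ for which each subgroup occurs are given explicitly for all but three families.
\end{abstract}

\section{Introduction}

The maximal subgroups of the finite exceptional groups are known except in types $E_7$ and $E_8$ \cite{cravenF4}, and type $E_7$ is almost finished \cite{cravenE7}. In type $E_8$ there is no complete list even over $\mathbb C$. We give one.

\begin{thm}\label{thm:complex} The finite maximal closed subgroups of $E_8(\mathbb C)$ are the groups in Table \ref{t:main}, together with one class each of $2^{5+10}.\SL_5(2)$, $5^3{:}\SL_3(5)$ and $(\Alt_5\times\Alt_6).2^2$.
\end{thm}

\begin{table}[ht]
\begin{center}\begin{tabular}{cccc}
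\hline Group & Classes & $K$ & $K_0$
\\\hline $\PGL_2(13)$ & $3$ & $\Q(y_7)$ & $K$
\\ $\PSL_2(16)$ & $2$ & $\Q(y_{17})$ & $\Q(\sqrt{17})$
\\ $\PGL_2(19)$ & $3$ & $\Q(y_9)$ & $K$
\\ $\PGL_2(25)$ & $3$ & $\Q(y_{13})$ & cubic subfield of $K$
\\ $\PSL_2(25).2_3$ & $1$ & degree at most $2$ & $\Q$
\\ $\PSL_2(29)$ & $3$ & $\Q(y_7,\sqrt{29})$ & $\Q(y_7)$
\\ $\PSL_2(31)$ & $2$ & degree at most $2$ & $\Q$
\\ $\PGL_2(31)$ & $1$ & $\Q$ & $\Q$
\\ $\PGL_2(31)$ & $2$ & $\Q(\sqrt2)$ & $K$
\\ $\PSL_2(32)$ & $1$ & $\Q(y_{11})$ & $\Q$
\\ $\PSL_2(41)$ & $3$ & $\Q(y_7,\sqrt{41})$ & $\Q(y_7)$
\\ $\PSL_2(49)$ & $1$ & $\Q(\sqrt5)$ & $\Q$
\\ $\PSL_2(61)$ & $1$ & $\Q(\sqrt{61})$ & $\Q$
\\ $\PSL_3(3)$ & $1$ & $\Q$ & $\Q$
\\ normalizer of ${}^2\!B_2(8)$ & \multicolumn{3}{c}{the classes found in \cite{GR02}}
\\\hline
\end{tabular}\end{center}
\caption{The almost simple maximal subgroups of $E_8(\mathbb C)$. Here $y_n=2\cos(2\pi/n)$.}\label{t:main}
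\end{table}

(In the table, $K$ is the field of definition of the conjugacy class of an embedding of the socle, and $K_0$ is that of the class of its image.)

\begin{thm}\label{thm:finite} Let $q$ be a power of a prime $p\geq17$, let $\bar G$ be almost simple with socle $E_8(q)$, and let $M$ be a maximal subgroup of $\bar G$ not containing $E_8(q)$. Suppose that $M$ is not of a known type, that is, the normalizer of the fixed points of a positive-dimensional subgroup, of a subfield subgroup, or of one of the last three groups in Theorem \ref{thm:complex}. Then $M=N_{\bar G}(M_0)$, where one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $M_0$ is in Table \ref{t:main}, its socle is not $\PSL_2(p)$, $(M_0,p)\neq(\PSL_2(16),17)$, and $\mathbb F_q$ is the residue field of $K$ at $p$;
\item $M_0\cong\PSL_3(5)$ and $q=p\equiv\pm2\bmod5$.
\end{enumerate}
Conversely, these groups are maximal in $E_8(q)$. There is one class in (ii). In (i) each class in the table yields one class, which is stable under exactly those field automorphisms that fix the residue field of $K_0$.
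\end{thm}

One point is left open. For $\PSL_2(25).2_3$ and the two classes of $\PSL_2(31)$ we do not decide whether $q$ is $p$ or $p^2$, and for ${}^2\!B_2(8)$ we do not compute $K$ or $K_0$.

The maximal subgroups of positive dimension are given in \cite{LS04}, as corrected in \cite{CST}. By \cite{borovik,CLSS,LS90} any unknown maximal subgroup is almost simple. The possible socles were listed in \cite{CG,LS99}, and many were removed by Litterick \cite{litterick} and Craven \cite{cravenmedium}. Conjugacy was settled for $\Alt_5$ by Frey \cite{frey}, and by computer for $\PSL_2(61)$ in \cite{CGL} and for $\PGL_2(31)$, $\PSL_2(32)$, $\PSL_2(41)$, $\PSL_2(49)$ and ${}^2\!B_2(8)$ by Griess and Ryba \cite{GR98,GR99,GR02}. We treat all of the remaining socles, using no computer beyond the quoted results.

Our main tool is deformation from a prime dividing the order of the subgroup. Serre \cite{serre} used this to construct embeddings; we use it also to count them. The use of an invariant $\mf{sl}_2$ in Proposition \ref{p:extend} follows the subalgebra method of Ryba and Craven (see \cite{cravenE7}), and the last step of Lemma \ref{l:dwork} adapts a rigidity argument of Yun \cite{yun}.

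\medskip

The paper is organized as follows. Section \ref{s:prelim} collects facts about traces and lifts. Section \ref{s:l33} treats $\PSL_3(3)$, Sections \ref{s:prime} and \ref{s:power} treat the groups $\PSL_2(r)$, and Section \ref{s:rest} treats the other socles. The two theorems are deduced in the final section.

\section{Traces, reductions and lifts}\label{s:prelim}

Unless we say otherwise, $\G$ has type $E_8$ over $\mathbb C$ or $\overline{\Q}_\ell$, as convenient, and $\g=\Lie\G$. A finite subgroup $H$, or an embedding $\rho:H\to\G$, is \emph{fixed-point-free} if $\g^H=0$. We write $\chi$ for its character on $\g$, and take characters of finite groups from \cite{atlas,abc}. Coroots have norm $2$.

The following can be read off from Kac coordinates (see \cite{CG,lawther05}).
\begin{itemize}
\item Involutions have centralizer $D_8$ or $A_1E_7$, and trace $-8$ or $24$. Elements of order $4$ have trace at least $-4$, and at least $0$ if the square has trace $-8$. Elements of order $6$ have trace at least $-3$. Rational elements of order $5$ have trace $-2$ (centralizer $A_4A_4$) or $23$.
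\item Elements $x=\exp(2\pi i\xi/3)$ of order $3$ have centralizer $A_8$, $A_2E_6$, $D_7T_1$ or $E_7T_1$, and trace $-4$, $5$, $14$ or $77$. The value of $\nu(x)=(\xi,\xi)/2\bmod 3$ is $1$, $0$, $2$ or $1$ respectively. Subgroups $3^2$ are toral, so $\nu$ is a quadratic form on them. If $x$ has trace $5$, let $\mf a(x)$ be the ideal $\mf{sl}_3$ of $\g^x$. An element of order $3$ commuting with and orthogonal to $x$ acts on $\mf a(x)$ either trivially or \emph{regularly}, that is, as $\mathrm{diag}(1,\omega,\omega^2)$.
\item The least dimension of the centralizer of an element of order dividing $n$ is $d_n=8+2\sum\lfloor e/n\rfloor$, summed over $e=1,7,11,13,17,19,23,29$. It is attained by three Galois conjugate classes for $n=7$, and by one rational and three Galois conjugate classes for $n=9$.
\end{itemize}

A finite subgroup is \emph{Lie primitive} if it lies in no proper closed subgroup of positive dimension. It is \emph{strongly imprimitive} if it lies in one that is stable under every automorphism of $\G$ (including field automorphisms) normalizing it. Comparing projective character degrees with the list in \cite{LS04} gives the following.

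\begin{lem}\label{l:prim} Let $H$ be simple and fixed-point-free, of order divisible by a prime at least $13$. Any maximal positive-dimensional subgroup containing $H$ has identity component $G_2F_4$, in which case $H\cong\PSL_2(13)$, or has identity component inside $D_8$ or $A_8$. If $C_\G(H)\neq1$ then $H$ lies in $D_8$ or $A_8$.
\end{lem}

Fix a prime $\ell$. Let $\mathcal O$ be the valuation ring of $\overline\Q_\ell$, $k$ its residue field and $W$ the Witt ring of $k$. Bars denote reduction. A \emph{lift} of $\rb:H\to\G(k)$ is a homomorphism to $\G(\mathcal O)$ reducing to $\rb$; lifts are counted up to conjugation by elements congruent to $1$. Put $h^i=\dim H^i(H,\bar\g)$. We use four standard facts (see \cite{BHKT,serre}).
\begin{enumerate}[label=(R\arabic*)]
\item Every $\rho$ is conjugate to a lift of a $\G$-completely reducible $\rb$. If $\rb$ is $\G$-irreducible then, by the Cartan decomposition, any element conjugating one lift to another lies in $\G(\mathcal O)$. So the conjugacy classes above $\rb$ are the orbits of the centralizer $C(\rb)$ on lifts. If $h^0=0$ then the stabilizer of a lift is its centralizer.
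\item If $\rb$ is irreducible and $h^0=0$, the lifts are the $\mathcal O$-points of a quotient $R$ of $W[[x_1,\dots,x_{h^1}]]$ by $h^2$ relations, and $R/\ell$ is Artinian by \cite{martin}. Their number is at most $\dim R/\ell$. Equality holds if $h^2\leq h^1$, since then $R$ is flat.
\item Suppose also that $H^i(H,\bar\g)\to H^i(J,\bar\g)$ is bijective for $i=1,2$, for example because $J$ is the normalizer of a trivial-intersection Sylow $\ell$-subgroup. Then the lifts of $\rb$ and of $\rb|_J$ are in bijection. Indeed, restriction is formally smooth, so the extensions of a given lift form a polydisc, and $R$ has only finitely many points.
\item If $D\leq\G_{\mathcal O}$ is diagonalizable, centralizes $\rb$, and $H^1(H,\bar\g/\bar\g^D)=0$, then every lift can be conjugated into $C_\G(D)$.
\end{enumerate}

For $\ell=13$ and $17$, the elements of order $\ell$ in $\G(k)$ have a dense class $\mathcal C_\ell$, namely $E_8(a_5)$ and $E_8(a_4)$. Its centralizer has dimension $d_\ell$ and two components. In characteristic $0$, call an element of order $\ell$ \emph{minimal} if its centralizer has dimension $d_\ell$. For $\ell=13$, Kac coordinates give six minimal classes with centralizer of type $A_2+3A_1$, which are Galois conjugate and have irrational trace, and one of type $2A_2$. For $\ell=17$ they give ten of type $4A_1$ and eight of type $A_2+A_1$.

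\begin{lem}\label{l:unip} Let $\ell\in\{13,17\}$. Every element $\bar c$ of order $\ell$ has a lift in each minimal class. If $\bar c\in\mathcal C_\ell$ then the component group of its centralizer permutes these lifts transitively, so there are at most two. There is only one for the types $A_2+3A_1$ and $4A_1$.
\end{lem}
\begin{proof} Take $c\equiv1$ in the class, and a parabolic subgroup $P$ with Levi factor $C_\G(c)$. The smooth scheme $\G\times^PcR_u(P)$ is proper over $\G$, and its generic fibre is the class of $c$. Its special fibre maps onto the closure of the Richardson class of $P$, which is $\mathcal C_\ell$ by order and dimension. Over $\mathcal C_\ell$ it is a single separable orbit, so the lifts correspond to the cosets of $C_P(\bar c)$ in $C_\G(\bar c)$. In the two named cases we may take $P$ to be the distinguished parabolic subgroup of $\bar c$, and this contains $C_\G(\bar c)$.
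\end{proof}

The first assertion also holds for $\ell=31$, with $P$ a Borel subgroup.

\section{From \texorpdfstring{$D_8$ to $\PSL_3(3)$}{D8 to PSL3(3)}}\label{s:l33}

\begin{prop}\label{p:l33} There is exactly one class of fixed-point-free subgroups $H\cong\PSL_3(3)$. They are self-normalizing, and $K=\Q$. Furthermore, an element of $\mathcal C_{13}$ has exactly two lifts of type $2A_2$.
\end{prop}
\begin{proof} Let $B=UT$ be the upper triangular subgroup, with root elements $x_{12}$, $x_{23}$ and $z=x_{13}$. Let $t_i\in T$ be the involution with $+1$ in position $i$, and let $s_1,s_2$ be the negatives of the permutation matrices $(23)$ and $(12)$. Then $P_i=\langle B,s_i\rangle=E_i{:}L_i$, where $E_1=\langle z,x_{12}\rangle$, $E_2=\langle z,x_{23}\rangle$, $Z(L_1)=\langle t_1\rangle$ and $Z(L_2)=\langle t_3\rangle$. By \cite[Table 6.323]{litterick} there are two possibilities for $\chi$. Both take the value $5$ on transvections and $-4$ on the other elements of order $3$. One takes the value $24$ on involutions, and the other is
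\[\chi_1=13+26_a+2(26_b+26_b^*)+27+2\cdot39,\]
with values $-8,0,1,0,1$ on elements of orders $2,4,6,8,13$. By character degrees $H$ is not in $D_8$ or $A_8$, so $C_\G(H)=1$.

\emph{Step 1: the subgroup $P_1$.} If $y\in U$ is regular unipotent then $\dim\g^{\langle z,y\rangle}=26$. As $y$ fixes at least $24$ dimensions of $\mf e_6$, it is regular on $\mf a(z)$. Suppose that $x_{12}$ and $x_{23}$ are too. Then the $10$-dimensional space $\g^U$ consists of the fixed points of $x_{23}$ on $\mf e_6^{x_{12}}$, of type $D_4T_2$. But $x_{23}$ either induces triality and fixes nothing in $T_2$, or is inner on $D_4$ and centralizes $T_2$. The dimension is then $8$, $14$ or at least $12$, a contradiction. So, after applying the graph automorphism, $\g^{E_1}$ has type $A_2^4$ and $\g^{E_2}$ has type $D_4T_4$. In particular, neither $\G$ nor the Galois group induces the graph automorphism of $H$.

Now $t_1$ inverts $E_1$, so is outer on each $A_2$ and has trace $-8$. Thus $\chi=\chi_1$. On $\mf a(z)$, the element $t_1$ centralizes $\SO_3$, and $\langle x_{23},t_2\rangle$ is a dihedral subgroup of this $\SO_3$. The action of $L_1$ on $\g^{E_1}$ is induced from this one, and $H^1(L_1,E_1)=0$. Hence $\rho|_{P_1}$ is unique up to conjugacy.

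\emph{Step 2: existence.} Let $\ell=13$, and let $\rb$ be any homomorphism with the Brauer character of $\chi_1$. Its composition factors are $11$, $16$ and projectives, so $\rb$ is irreducible. An element $\bar c$ of order $13$ has at most $20$ Jordan blocks, so lies in $\mathcal C_{13}$. An element of order $3$ normalizing $\langle\bar c\rangle$ must fix each of its (at most two) lifts of type $2A_2$. These therefore extend uniquely to $13{:}3$, and then to $H$ by (R3). There are no other lifts of $\rb$, as $\chi_1(c)$ is rational.

In characteristic $13$ the simple module of dimension $16$ is orthogonal. It has character values $-2$ and $1$ on the elements of order $3$, and $0$ on those of even order. The resulting $\rb_0:H\to D_8$ has the Brauer character of $\chi_1$, so has a lift $\rho_0$. The central involution $\sigma$ of $D_8$ cannot fix this lift. This proves existence and the last assertion.

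\emph{Step 3: uniqueness.} Arrange that $\sigma$ centralizes $\rho_0(P_1)$, and let $\Sigma$ be the set of fixed-point-free embeddings agreeing with $\rho_0$ on $P_1$. Then $\sigma$ acts freely on $\Sigma$. As $\bar\g^{P_1}=0$, the group $P_1$ fixes just one point of the Bruhat--Tits building, so every $\rho\in\Sigma$ is integral. By Step 2 there is a second $\rho'\in\Sigma$ with the same reduction. Since $13\nmid|P_2|$, the restrictions of $\rho$ and $\rho'$ to $P_2$ are conjugate by some $\gamma\equiv1$ in $S=C_\G(B)^\circ$. We show that $\rho'=\rho^\sigma$.

We have $\g^U=\mf t\oplus\mf d$, where $\mf t$ is a Cartan subalgebra of $\mf a(z)$ and $\mf d\cong\mf{sl}_3$ is diagonal in the other three factors $A_2$. On $\mf d$, $t_3$ is a half-turn in the $\SO_3$ centralized by $t_1$, and $S$ is the torus of rotations about its axis. The weights of $S$ on $\g$ lie in $[-3,3]$.

As $t_3$ has trace $-8$ on $\g^{E_2}$, it inverts $T_4$ and has fixed points $\mf{sl}_2^4$ on $\mf{so}_8$. The element $x_{12}$ permutes three of these factors, and fixes a line $\langle v_0\rangle$ in the fourth. An inner automorphism of $\mf{so}_8$ that moves the four factors cannot square to $t_3$, so $Q=O_2(L_2)$ normalizes each. Since $\dim\g^{E_2Q}=3$, either (a) $Q$ centralizes the fourth factor and induces a four-group on the others, or (b) $Q$ fixes no non-zero vector in the fourth factor.

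We exclude (b). Let $V_i$ be the part of $\g^U$ on which $T$ acts with kernel $\langle t_i\rangle$. Applying $s_i$ and averaging over $U$ gives similarities $\tau_2:V_1\to V_2$ and $\tau_1:V_2\to V_3$. Let $v_1\in V_1$ span the $P_1$-stable line of the constituent $13$; then $v_2=\tau_1\tau_2v_1$ spans its $P_2$-stable line. The four components of $v_1$ in $A_2^4$ have equal length, so $v_1$ makes an angle $\pi/3$ with $\mf t$. As $\tau_2$ preserves $\mf t$ and $\mf d$, the vector $v_2$ makes an angle $\pi/3$ with the line $\langle v\rangle=\tau_1(\mf t\cap V_2)$. Now $V_3\leq\mf d$ is the space of symmetric matrices commuting with $t_3$. In it, $v_0$ and $v$ are axially symmetric about perpendicular axes, so their lines also meet at $\pi/3$. In case (b) we have $v_2\perp v_0$, so the angle $\alpha$ between $v_2$ and the projection of $v$ to $v_0^\perp$ satisfies $\cos^2\alpha=1/3$. The same holds for $\rho'$. But $S$ rotates $v_0^\perp$, and this equation has simple roots modulo $13$. Hence $\gamma=1$, a contradiction.

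In case (a) the possible actions of $Q$ on $\mf{so}_8$ form one $S$-orbit, being given by a four-group in $\SO_3$ normalized but not centralized by $t_1$. Two extensions of $\rho|_B$ to $P_2$ with the same action differ by a cocycle $L_2\to T_4[2]$ vanishing on $B\cap L_2$. Such a cocycle is a homomorphism from the augmentation submodule of the permutation module on four points. The head of this submodule has dimension $2$ and occurs only once in $T_4[2]$, so there are at most two cocycles, and at most two $S$-orbits of extensions. The orbit of $\rho_0$ contains $\rho_0^\sigma$. Therefore $\sigma$ stabilizes each orbit.

Finally, we claim that an orbit contains at most three members of $\Sigma$. The involution of $S$ centralizes $P_2$, so $f(\theta)=\mathrm{tr}(s_1\theta s_2\theta^{-1})+4$, for $\theta\in S$, is a Laurent polynomial in $\theta^2$ with exponents in $[-3,3]$. At a member of $\Sigma$ the element $s_1s_2$ has semisimple centralizer $A_8$, so is a critical point of the trace, and $f$ has a double zero. It remains to see that $f\neq0$. Work in the compact form. The element $s_1\theta s_2\theta^{-1}$ induces triality on both factors of $\g^T=\mf{so}_8\oplus\mf{so}_8$, and permutes the other $T$-eigenspaces. Its trace on a factor has the form $1+2\cos a+2\cos b+2\cos(a+b)\geq-2$, with equality only if its cube acts trivially. So if $f=0$ then the braid relation holds for all $\theta$, by continuity. Then $\Sigma$ is infinite, which is impossible as $C_\G(P_1)$ is finite.

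Thus the orbit of $\rho$ meets $\Sigma$ in $\{\rho,\rho^\sigma\}$, so $\rho'=\rho^\sigma$ and $\rb(H)\leq D_8$. As $P_1$ is irreducible on the natural module, $\rb=\rb_0$, and $\rho$ is $\rho_0$ or $\rho_0^\sigma$.
\end{proof}

\section{The groups \texorpdfstring{$\PSL_2(r)$}{PSL2(r)} and their defining characteristic}\label{s:prime}

In this section and the next, $H=\PSL_2(r)$ has Borel subgroup $B=U\langle t\rangle$, $1\neq u\in U$, and $c$ generates a non-split torus. Let $m$ and $n$ be the orders of $t$ and $c$, and for odd $r$ let $\delta$ be the diagonal automorphism. If $H$ is fixed-point-free then, checking one irreducible character at a time,
\begin{equation}\label{e:rr}\dim\g^t=s+\dim\g^B,\qquad\dim\g^c=s-\dim\g^B,\qquad\text{where } s=(248-\dim\g^U)/m.\end{equation}
So $(d_m+d_n)/2\leq s\leq248/m$, and $s\leq(248-d_r)/m$ if $r$ is prime. These bounds force
\begin{equation}\label{e:min}\dim\g^t=d_m,\quad\dim\g^c=d_n\qquad(r=7,11,13,16,17,19,25,29,31,32,41,49,61).\end{equation}

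Let $\ell\geq7$. We use the \emph{optimal} homomorphisms $\phi:\SL_2\to\G_k$ of \cite{seitz,mcninch}. Those taking a fixed root element to a given $u$ of order $\ell$ are permuted simply transitively by $R_u(C_\G(u))$. Moreover, $\phi$ and $d\phi$ have the same centralizer, and $\bar\g$ is a tilting module with weights at most $2\ell-2$.

\begin{prop}\label{p:extend} Let $\ell\geq7$ and let $\rb:\PSL_2(\ell)\to\G(k)$ be $\G$-completely reducible. If $\ell=7$, assume that $\rb(u)$ is not in class $A_6$ or $A_6+A_1$. Then $\rb$ is the restriction of an optimal homomorphism.
\end{prop}
\begin{proof} Put $S=\SL_2(\ell)$. It suffices to extend $\rb$ to a homomorphism $\psi$ of algebraic groups. For we may then take $\psi$ completely reducible, so by \cite[Theorem 1]{LS03} it is a commuting product of distinct Frobenius twists of optimal homomorphisms. Dropping the twists preserves $\psi|_S$ and shortens the cocharacter of $\psi$, so a shortest $\psi$ is optimal.

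By passing to Levi subgroups and using induction on rank, we consider an irreducible homomorphism from $S$ to a simple group $X$. If $X$ is classical, we extend the simple summands of the natural module. So let $X$ be exceptional, and put $\mf x=\Lie X$ and $A=\Hom_S(\mf{sl}_2,\mf x)$.

Suppose that $A\neq0$. Every $S$-stable subalgebra is $X$-completely reducible \cite{BMRT}. An abelian one is therefore toral, and $S$ acts on it through the Weyl group. A non-trivial such action requires $\ell=7$ and one of the excluded classes, so no abelian subalgebra is isomorphic to $\mf{sl}_2$ as a module. Since $\Lambda^2\mf{sl}_2\cong\mf{sl}_2$, the space $A$ is a commutative algebra, so contains $\iota\neq0$ with $\iota^2\in\{0,\iota\}$. The first option gives an abelian image, so $\iota$ is a Lie homomorphism. It is restricted, since the elements $\iota(x)^{[\ell]}-\iota(x^{[\ell]})$ commute.

There are only finitely many classes of completely reducible restricted homomorphisms $\mf{sl}_2\to\mf x$: this is clear for $\mf{gl}(\mf x)$, and the map between the invariant-theoretic quotients of triples is finite by \cite{LMT}. So the reductive group $N_X(\iota(\mf{sl}_2))$ induces all of $\PGL_2$. It is smooth, as centralizers are, and so $\iota$ is the differential of a homomorphism from $\SL_2$. Semisimplifying and applying \cite{LS03} gives $\iota=d\phi$ with $\phi$ optimal. Then our homomorphism is the product of $\phi$ and an irreducible homomorphism to $C_X(\phi)^\circ$, and induction applies.

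Suppose that $A=0$. By coprime action there is an optimal $\phi$ through $u$ such that $t$ acts as $\phi(t)s$ with $s\in C_X(\phi)$. Then $d\phi$ is $B$-equivariant and its transfer to $S$ vanishes, so by the Mackey formula it factors through a projective $kU$-module. Hence the Casimir element kills every non-projective summand $L(a)$ of $\mf x$, and the Jordan blocks of $u$ have sizes $1$, $\ell-1$ or $\ell$. By \cite{lawther95}, apart from the excluded class $A_6$ of $E_7$, either $u$ is regular, or there is a block of size $1$ and $C_X(\phi)^\circ$ is semisimple. An irreducible $\PSL_2(\ell)$ containing a regular unipotent element lies in a subgroup $A_1$ by \cite{BT}. In the other case the image of $\Lie C_X(\phi)$ in $\hat H^0(U,\mf x)$ is a non-zero semisimple Lie algebra, on which $s$ has a non-zero fixed point. Then $\hat H^0(S,\mf x)=\hat H^0(B,\mf x)\neq0$, so $S$ fixes a non-zero vector of $\mf x$, contradicting irreducibility.
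\end{proof}

\begin{prop}\label{p:defining} If $\ell\geq17$ then every subgroup $H\cong\PSL_2(\ell^a)$ of $\G(k)$ is strongly imprimitive.
\end{prop}
\begin{proof} A reducible subgroup has a positive-dimensional centralizer or lies in a canonical parabolic subgroup, so assume that $H$ is irreducible. If $a=1$ then $H$ extends to an optimal $\phi$. This is unique, since $H$ centralizes no non-trivial unipotent element, and we are done.

Let $a\geq2$, and let $\exp$ be the Springer isomorphism extending the exponential of \cite{seitz} (see \cite{sobaje}). The elements $x$ with $x^{[\ell]}=0$ that are fixed by $C_\G(U)$ form an abelian subalgebra $\mf n$, and $U\leq\exp\mf n$. Place $\exp\mf n$ in the unipotent radical of a $B$-stable parabolic subgroup. Working down its central series, on whose layers $\exp$ is linear, we find unique $t$-eigenvectors $e_0,\dots,e_{a-1}\in\mf n$ such that $U$ is parametrized by
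\[x(s)=\textstyle\prod_i\exp(s^{\ell^i}e_i),\qquad s\in\mathbb F_{\ell^a}.\]
We claim that some $e_i$ has height at most $15$, where the height is the largest weight of an associated cocharacter on $\bar\g$. Rescaling $e_1$ deforms the embedding of $B$, hence that of $H$ as in (R3), and $H$ is rigid by \cite{martin}. So some cocharacter fixes $e_0$ and has positive weight on $e_1$. If $e_0$ has height at least $16$, the Levi subgroup centralizing this cocharacter contains $D_5$. Then $e_1$ lies in the closure of the Richardson orbit for $D_5$, which has height $14$. This proves the claim.

Replacing $s$ by a Frobenius power, take this $e_i$ to be $e_{a-1}$. The other heights are at most $2\ell-2$, so $\mathrm{Ad}\,x(s)$ is a polynomial of degree less than $\ell^a$. Hence $x(k)$ stabilizes every $H$-submodule of $\bar\g$. There is a proper non-zero submodule, since a non-zero $e_j$ is a $B$-eigenvector of weight $2\ell^j$. The common stabilizer of all submodules is the required subgroup.
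\end{proof}

We return to characteristic $0$, with $r=\ell$. If $\phi$ factors through $\PGL_2$, let $n_j$ be the multiplicity in $\bar\g$ of the Weyl module of dimension $2j+1$.

\begin{lem}\label{l:quadrics} Suppose that $\rb=\phi|_H$ is irreducible. Then $h^1=n_{m-1}-n_{m+1}$ and $h^2=n_1-n_{2m-1}$. There are at most $2^{h^1}$ lifts, and exactly this many if $h^2\leq h^1$. If $h^1=1$ and there are two lifts then $\delta$ interchanges them.
\end{lem}
\begin{proof} The non-projective summands of $\bar\g$ are the $L(2j)$ with $j<m$, with multiplicity $n_j-n_{2m-j}$. The Brauer tree gives the formulae for $h^1$ and $h^2$.

Let $\mathrm{pr}:\mathrm{End}(\bar\g)\to\bar\g$ be orthogonal projection, and put $\Lambda(g)=-\sum_{a=1}^{\ell-1}a^{-1}\mathrm{pr}(\mathrm{Ad}\,g^a)$. This equivariant morphism is \'etale at $1$, hence at all unipotent elements. We have $\Lambda(g^\ell)=\Lambda(g)^{[\ell]}$, as one checks on a split torus, and $\Lambda(g^a)=a\Lambda(g)$ if $g^\ell=1$. Grade $\bar\g$ by $\phi$, with $e=\Lambda(u)$ in degree $1$. Comparing with deformations of $B$, we see that $R/\ell$ is defined by the equation $X^{[\ell]}=0$ on a slice $X=e+x+y$, where $x\in\bar\g(1-m)$ and $y\in\bar\g(1-2m)$. Give $x$ weight $1$ and $y$ weight $2$. The component of $X^{[\ell]}$ in $\bar\g(\ell-im)$ has weight $i$. Since $[X,X^{[\ell]}]=0$ and $\mathrm{ad}\,e$ is injective in negative degrees, the components with $i\leq2$ generate the ideal. So the Artinian ring $R/\ell$ is defined by quadrics in $h^1$ variables, which $\delta$ negates. Now apply (R2).
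\end{proof}

\begin{prop}\label{p:prime} For $\ell=7,11,17$ no subgroup $\PSL_2(\ell)$ of $\G$ has trivial centralizer. For $\ell=13$, $19$, $29$, $31$, $41$, $61$ the normalizers of those with trivial centralizer are as in Table \ref{t:main}.
\end{prop}
\begin{proof} Let $\rho$ be fixed-point-free, with $\rb$ completely reducible. If $\ell=7$ then $\dim\g^u=38$ by (\ref{e:rr}), which excludes the class $A_6+A_1$. For the class $A_6$ we would have $\dim\bar\g^u=38$. Then $H^1(U,\g_{\mathcal O})=0$, so $H^1(H,\g_{\mathcal O})=0$ and $h^0=0$, whereas the last step of the proof of Proposition \ref{p:extend} gives $h^0\neq0$. Hence $\rb=\phi|_H$ in all cases, for an even class with $n_j=0$ for $j\geq\ell$.

An element of order $d$ in the image of $\phi$ has centralizer of dimension $\sum_jn_j(1+2\lfloor j/d\rfloor)$. Imposing (\ref{e:min}) on the even classes (see \cite{LT} for the $n_j$) leaves those in Table \ref{t:even}. Counting eigenvalues shows that for $\ell=13$ the three rows give the three possible classes of $c$. Likewise, for $\ell=17,19$ the four rows give the four possible classes of order $9$, with $E_8(a_6)$ giving the rational one. For these primes we may pass between the irrational rows by replacing $\rho$ with a Galois conjugate. For $\ell\geq13$ and a distinguished class, $\phi|_H$ is irreducible, since otherwise its semisimplification would give a non-distinguished row with the same Brauer character.

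\begin{table}[ht]
\begin{center}\begin{tabular}{clcc}
\hline Class & The $j$, with multiplicities $n_j$ & $C_\G(\phi)$ & $\ell$
\\\hline $E_8$ & $1,7,11,13,17,19,23,29$ & $1$ & $31,41,61$
\\ $E_8(a_1)$ & $1,5,7,9,11,13,14,17,19,23$ & $1$ & $29,31,41$
\\ $E_8(a_2)$ & $1,3,5,7,8,9,11^2,13,14,17,19$ & $1$ & $29,31,41$
\\ $E_8(a_3)$ & $1^2,4,5^2,7,8,9^2,11,13^2,14,17$ & $Z(A_1E_7)$ & $19,29,31$
\\ $E_8(a_4)$ & $1,2,3,4,5^2,7^3,8,9^2,11^2,13,14$ & $Z(D_8)$ & $17,19,29,31$
\\ $E_8(a_5)$ & $1^3,2,3,4,5^4,6^2,7^3,8,9,10,11^2$ & $Z(D_8)$ & $13,17$
\\ $E_8(b_5)$ & $1^4,2,3^2,4^3,5^3,7^3,8^3,9^2,11$ & $\Sym_3$ & $19$
\\ $E_8(a_6)$ & $1^3,2,3^5,4^3,5^3,6^3,7^3,8,9^2$ & $\Sym_3$ & $17,19$
\\ $E_8(b_6)$ & $1^4,2^4,3^5,4^3,5^6,6^2,7^3,8$ & $\Sym_3$ & $13,17$
\\ $D_5+A_2$ & $0,1^8,2^5,3^5,4^5,5^7,6^2,7$ & $T_1.2$ & $13$
\\ $E_8(a_7)$ & $1^{10},2^{10},3^{10},4^6,5^4$ & $\Sym_5$ & $7,11$
\\\hline
\end{tabular}\end{center}
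\caption{Reductions of fixed-point-free subgroups $\PSL_2(\ell)$.}\label{t:even}
\end{table}

For $\ell=7,11$ there are at most $2^4$ and $2^6$ lifts, so $\Sym_5$ has no regular orbit. For $E_8(a_6)$ there are at most two lifts, so $\Sym_3$ has none. For $E_8(a_4)$ the half-spin module of $D_8$ accounts for $j=2,4,5,7,8,9,11,14$. If $\ell=17$ or $29$ it has zero $H^1$, so all lifts lie in $D_8$ by (R4). This disposes of $\ell=7,11,17$.

For $\ell=13,19,31$, character degrees and Lemma \ref{l:prim} show that centralizers are trivial. The pairs $(13,E_8(a_5))$ and $(19,E_8(a_4))$ have $h^1=h^2=1$, so each gives a single class of embeddings, necessarily stable under $\delta$. With their Galois conjugates these give the rows $\PGL_2(13)$ and $\PGL_2(19)$.

For $\ell=29,41,61$, each remaining row has $h^1=h^2$ and gives two classes of embeddings. (For $E_8(a_3)$ there are four lifts, none inside $A_1E_7$.) The Weyl group has no element of order $\ell-1$, so the class of $u$ has field of definition $\Q(\sqrt\ell)$, and $\delta$ interchanges the two embeddings. For $E_8(a_1)$ with $\ell=29$ the class of $t$ is irrational, as is the class of $c$ for $E_8$ with $\ell=41$; in both cases the trace generates $\Q(y_7)$. This gives the stated fields.

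Let $\ell=31$. The rows $E_8(a_1)$ and $E_8(a_2)$ each give two embeddings interchanged by $\delta$, and their characters on $\langle c\rangle$ are rational and distinct. The other three rows give at most one class each, stable under $\delta$, and all occur because there are three classes of $\PGL_2(31)$ \cite{GR98}. The eigenvalues of $c$ show that $E_8$ and $E_8(a_4)$ are conjugate over $\Q(\sqrt2)$.
\end{proof}

\section{The groups \texorpdfstring{$\PSL_2(r)$ for $r=8,16,25,32,49$}{PSL2(r) for r=8,16,25,32,49}}\label{s:power}

\begin{lem}\label{l:tate} Suppose that $n$ is a power of the odd prime $\ell$ and $h^0=0$. Then $H^i(H,\bar\g)\cong H^i(\langle c\rangle,\bar\g)$ for $i=1,2$, and $\dim\bar\g^c=\dim\g^c$ for any lift.
\end{lem}
\begin{proof} As $N_H(\langle c\rangle)$ is dihedral, $H^i(\langle c\rangle,V)=\hat H^i(H,V)\oplus\hat H^{i-2}(H,V)$ for $i>0$. By self-duality $\hat H^{-1}$ and $\hat H^0$ vanish on $\bar\g$. Similarly $H^1(\langle c\rangle,\g_{\mathcal O})=0$.
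\end{proof}

Let $r\in\{16,25,49\}$ and let $\rho$ be fixed-point-free. By (\ref{e:rr}) and (\ref{e:min}), $\dim\g^U=8$ and $\g^B=0$. So $\mathbf T=C_\G(U)^\circ$ is a maximal torus, on which $t$ acts as an elliptic element $w$ of the Weyl group. Let $Y$ be the cocharacter lattice. After choosing an additive character of the prime field, $\rho|_U$ is $v\mapsto\mathrm{Tr}(v\bar X)$, for a $w$-eigenvector $\bar X\in Y\otimes\mathbb F_r$ on which no root vanishes. Lift it to a regular eigenvector $X\in Y\otimes W(\mathbb F_r)$. Thus $w$ is regular of order $m$, and its centralizer, of order $30$, $288$ or $24$, acts on the possible $\bar X$. For $r=16$ there are $15$ of these, forming one orbit. For $r=49$ there are $48$, forming two orbits that are interchanged by $\delta$ and stable under $\mathbb F_7^\times$. For $r=25$ the action is free, and fewer than $2\cdot288$ vectors avoid the reflecting lines, so there is one orbit. These orbits determine $\rho|_B$ up to conjugacy.

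Let $\lambda$ be half of the Dynkin cocharacter of $E_8(a_4)$, $E_8(a_5)$ or $E_8(a_1)$ respectively. It takes the value $m-1$ on the highest root, so $\lambda/m$ and $\lambda/n$ lie in the same facet of the affine apartment. Call the class of $\exp(2\pi i\lambda/n)$ \emph{special}.

\begin{lem}\label{l:dwork} For a suitable choice of generator $c$, each class of $\rho|_B$ extends to at most one class of $\rho$ with $\rho(c)$ special.
\end{lem}
\begin{proof} Here let $\ell$ be the prime dividing $r$, and $\pi^{\ell-1}=-\ell$. The quotient of $\mathbb P^1_k$ by $H$ is a line, with coordinate $x$ say. The cover is branched only at $0$, with inertia group $\langle c\rangle$, and at $\infty$, with inertia group $B$ and local equations $y^r-y=z$, $z^m=x$. Its \'etale part lifts to a connected $H$-cover of a rigid-analytic annulus $\varepsilon<|x|<\varepsilon^{-1}$. As the integral Robba ring is henselian, near the two ends this is induced from the covers with the same local equations (see \cite{matsuda}). So $\rho$ defines a flat $\G$-bundle on the annulus. This determines $\rho$ up to conjugacy, as the action on horizontal sections upstairs.

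At the inner end the bundle extends to a regular connection on a disc with an orbifold point of order $n$. At the outer end, consider $\theta(y)=\exp(\pi(y-y^r)X)\in\mathbf T$. By Dwork \cite{dwork} this converges on a disc of radius greater than $1$, and satisfies $\theta(v\cdot y)=\rho(v)\theta(y)$ for $v\in U$. Also $\theta(t\cdot y)=\rho(t)\theta(y)\rho(t)^{-1}$. Hence $\theta$ identifies our bundle with the $\rho(t)$-equivariant connection $d+\pi X\,dz$. Gluing and GAGA give an algebraic connection on the projective line, with orbifold points of orders $n$ and $m$. We show that it is unique.

By the Birkhoff decomposition the bundle is trivial on $\mathbb G_m$, and is given at $0$ and $\infty$ by two points $\xi_0,\xi_\infty\in Y\otimes\Q$. We may take $\xi_0=\lambda/n$. Write the connection as $d+A\,dx/x$, and expand $A$ in affine root spaces. Regularity at $0$ fixes the term in $\Lie\mathbf T$, and says that every other affine root $a$ occurring has $a(\xi_0)>0$, hence $a(\lambda/m)\geq1/m$. The condition at $\infty$ says that $a(\xi_\infty)\leq1/m$, and that the terms with equality sum to an element $X'$ with $(X',\exp2\pi i\xi_\infty)$ conjugate to $(\pi X,\rho(t))$. So $X'$ lies in the parabolic subalgebra defined by $\lambda/m-\xi_\infty$, which is $t$-stable. As $X'$ is regular semisimple and $w$ is elliptic, $\xi_\infty=\lambda/m$. Then $A$ is determined by $X'$, and $X'$ is unique up to conjugacy by $C_\G(\lambda)$, which acts by automorphisms of the bundle.
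\end{proof}

\begin{prop}\label{p:power} For $r=16,25,32,49$, the normalizers of the subgroups $\PSL_2(r)$ with trivial centralizer are as in Table \ref{t:main}.
\end{prop}
\begin{proof} For $r=32$ there is one class of subgroups \cite{GR98}. The element $c$ lies in one of five regular classes of order $33$, which are permuted regularly by squaring and by $\mathrm{Gal}(\Q(y_{11})/\Q)$. For $r=49$ an embedding exists \cite{GR99}. There are two possible classes for $c$, conjugate over $\Q(\sqrt5)$ and interchanged by the field automorphism. So Lemma \ref{l:dwork} gives four classes of embeddings, permuted regularly by $\mathrm{Out}(H)$.

We next show that fixed-point-free embeddings exist for $r=16,25$. For $r=16$, embed $H$ in $D_8$ via $15+1$. Then involutions, $t$, $t^3$ and $t^5$ have traces $-8$, $1$, $-2$ and $-4$, whence $\g^B=0$. For $r=25$, use $H\cong\Omega_4^-(5)\leq\PSL_4(5)\leq E_8(4)$ \cite{CLSS}. The module restricts to the radical of $5^3{:}\SL_3(5)$ as twice the sum of the non-trivial characters, and $u$ fixes only four of these. So $u$ has trace $-2$, and as above $t$ acts on the maximal torus $C(U)^\circ$ as a regular element of order $12$. Hence the composition factors are four of degree $26$, and others of degrees $24$ and $12$. Degree $12$ would force $\dim\bar\g^c<d_{13}$. So no factor lies in the principal $2$-block, $h^2=0$, and the embedding lifts.

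Now let $\ell=n$, which is $17$ or $13$. For any fixed-point-free $\rho$, the constituents of $\chi$ have degree $r-1$ or are induced from faithful characters of $\langle t\rangle$. So $\bar\g$ has no trivial factor, $\rb$ is irreducible, and $\bar c\in\mathcal C_\ell$ by Lemma \ref{l:tate}. By (R3) the lifts of $\rb$ are those of $\bar c$. One of these is special, so $\rb$ is unique up to conjugacy by Lemma \ref{l:dwork}. Also, the field automorphism of order $2$ fixes no constituent of $\chi$. It is therefore not induced by $\G$ when $C_\G(H)=1$, since no involution has trace $0$.

Let $r=16$. Then $C(\rb)=Z(D_8)$, so by Lemma \ref{l:unip} there is one class of embeddings for each of the $18$ minimal classes. The ten of type $4A_1$ lie in $D_8$. But $D_8$ contains at most ten classes of fixed-point-free embeddings: eight via $15+1$ and two via $16$. So the other eight have trivial centralizer. They are permuted regularly by $\mathrm{Gal}(\Q(y_{17})/\Q)$, and form two orbits under $\mathrm{Out}(H)$.

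Let $r=25$. All centralizers are trivial by Lemma \ref{l:prim}, so $C(\rb)=1$. The six classes of type $A_2+3A_1$ give one embedding each, stable under $\delta$, and hence three classes of $\PGL_2(25)$. The class $2A_2$ gives two embeddings, by Proposition \ref{p:l33}. If one were stable under $\delta$, an element of order $26$ would fix exactly one line in each of the ten constituents. This is impossible, since an involution in $A_2A_2T_4$ has centralizer of dimension at least $12$. So the stabilizer in $\mathrm{Out}(H)=2^2$ is the third subgroup of order $2$.
\end{proof}

\begin{prop}\label{p:l28} Every subgroup $H\cong\PSL_2(8)$ of $\G$ has non-trivial centralizer.
\end{prop}
\begin{proof} Let $H$ be fixed-point-free. By (\ref{e:rr}), involutions have trace $-8$, $\dim\g^B=4$ and $\dim\g^c=28$. So $C_\G(U)^\circ$ has type $A_1^8$ \cite{CG}, and $t$ permutes seven factors and acts non-trivially on the eighth. In particular $B$ centralizes no root subgroup $A_1$. There are two evident fixed-point-free embeddings: $\rho_0$ into $A_8$ via a module $V$ of dimension $9$, and $\rho_1$ into $D_8$ via $V$ and an irrational $7$-dimensional module. Put $f_1=\chi(c)+1$ and $f_2=\chi(c)-\chi(c^2)$. Both vanish for $\rho_0$. For $\rho_1$ they are $\zeta^{-2}(\zeta-1)(\zeta^3-1)$ and $3(\zeta^2+\zeta^{-2})$, with $\zeta$ of order $9$. For each $V$, these embeddings realize all four possible classes of $c$. We show that there are no others.

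Let $\ell=3$, with $\rb$ completely reducible. Elements of order $9$ have at least $30$ Jordan blocks on $\bar\g$ \cite{lawther95} (see the correction recalled in \cite[Section 4]{CST}), so $h^0\neq0$ by Lemma \ref{l:tate}. The simple modules have dimensions $1$, $7$ and $9$. So a proper Levi subgroup in which $H$ is irreducible has type $A_6$, $D_4$, $D_5$, $E_6$ or $E_7$, and all of these centralize a root $A_1$. Hence $\rb$ is irreducible. It therefore fixes a toral element, whose centralizer must be $A_8$, and $\rb=\rb_0$ for some $V$.

The centralizer of $\rho_0$ is the linearly reductive group scheme $\Gamma=\mu_3\rtimes2$ over $W$. As $\Lambda^3V$ is induced from the sign character of $\Sym_3$, it has $H^0=0$ and $H^1=k$ modulo $3$. So $\Gamma_k$ is the whole stabilizer of $\rb$. Take a $\Gamma$-stable formal slice to the orbit through $\rho_0$; every lift is conjugate to one of its points. Deformations inside $A_8$ are trivial, since $V$ is projective. So the slice has two coordinates $x,y$, of opposite weights for $\mu_3$ and interchanged by the involution. Its $\Gamma$-orbits are separated by $a=xy$ and $b=x^3+y^3$, and $f_1,f_2$ are given by series in $W[[a,b]]$ without constant term.

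The embedding $\rho_1$ is defined over $W[y_9]$ and is fixed by an involution. We may therefore take $x=y\in W[y_9]$ there, of valuation at least $1/3$. At this point $f_1$ has valuation $2/3$ and $f_2$ has valuation $1$. It follows that $x$ has valuation $1/3$, that the coefficient of $a$ is a unit in $f_1$ but not in $f_2$, and that the coefficient of $b$ is a unit in $f_2$. Thus $W[[a,b]]=W[[f_1,f_2]]$, and a lift is determined up to conjugacy by the class of $c$.
\end{proof}

\section{The remaining socles}\label{s:rest}

Two embeddings of $\Alt_4$, or of $\Alt_5$, that are conjugate element by element are conjugate. Indeed, in the compact form the triples from three given classes with product $1$ form a connected set \cite[Theorem 7.2]{AMM}, and homomorphisms from a finite group are rigid.

If $x$ has order $3$ and trace $14$, let $h_x\in\g$ be the cocharacter of norm $4$ of $Z(C_\G(x))$ with $x=\exp(2\pi ih_x/3)$.

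\begin{lem}\label{l:span} Let $\Alt_d\leq\G$, with $3$-cycles of trace $14$ and double transpositions of trace $-8$. Then the span $\mf m$ of the $h_x$, for $3$-cycles $x$, is a subalgebra.
\end{lem}
\begin{proof} Each natural $\Alt_4$ is conjugate to the tetrahedral subgroup of a principal $\SO_3$ in $2A_2$. So its elements $h_x$ span an $\mf{so}_3$, and $h_{123}-h_{124}+h_{134}-h_{234}=0$. Disjoint $3$-cycles give commuting elements. For five distinct letters let $F(a,b,c,d,e)$ be $[h_{abc},h_{cde}]$ modulo $\mf m$. The linear relation shows that $F$ is unchanged by cycling the first three or the last three letters, hence by all even permutations. But $F(d,e,c,a,b)=-F(a,b,c,d,e)$, so $F=0$.
\end{proof}

The tori $Z(C_\G(x))^\circ$ have weights in $[-2,2]$ on $\g$, so they stabilize $\mf m$ and generate a proper subgroup. Thus in this situation $\Alt_6$ and $\Alt_7$ are strongly imprimitive. The argument is equally valid in characteristic at least $17$.

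\begin{prop}\label{p:alt} A subgroup $H\cong\Alt_5$, $\Alt_6$, $\Alt_7$ or $\PSU_4(2)$ has non-trivial centralizer or is strongly imprimitive.
\end{prop}
\begin{proof} Let $H$ be fixed-point-free. We work in the compact form, and use the subgroup $S\times\Sym_5$, where $S\cong\SO_3$ belongs to the class $E_8(a_7)$ and has a cocharacter of norm $20$. Elements of this $\Sym_5$ with cycle types $2$, $2^2$, $3$, $4$, $5$ have traces $24$, $-8$, $5$, $0$, $-2$ \cite{sommers}. For $H=\Alt_5$ the traces must be $-8$, $-4$, $-2$, so $H$ is conjugate into $S$ and is centralized by $\Sym_5$.

In $\Alt_6$ the form $\nu$ takes opposite values on the two classes of order $3$. For $H=\Alt_7$, elements of order $7$ are rational in $\G$, so have trace at least $3$. The equation $\sum_H\chi=0$ and the bounds of Section \ref{s:prelim} then force the hypotheses of Lemma \ref{l:span}. For $H=\Alt_6$ they force traces $-8$ and $-2$ on elements of orders $2$ and $5$, and traces $\{14,-4\}$ or $\{5,5\}$ on those of order $3$. In the first case Lemma \ref{l:span} applies, possibly after an outer automorphism.

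In the second case we may assume that the point stabilizer $\Alt_5$ lies in $\Sym_5$. The normal four-group of $\Alt_4$ has centralizer $D_4D_4.2$, and $\dim\g^{\Alt_4}=22$, so $C_\G(\Alt_4)=G_2\times\PSU_3$. As $\dim\g^{\Sym_4}=17$, the transposition $(12)$ centralizes $G_2\times\SO_3$. The norm $20$ can only split as $14+6$, so $S$ projects to a principal subgroup of each factor. Write $(12)(56)=g_1g_2\cdot(12)$ with $g_1\in G_2$ and $g_2\in\PSU_3$. Then $g_1^2=1$ and $(12)$ inverts $g_2$. Put $\sigma=(45)$ and $x=(123)$, so that $g_1g_2\sigma$ is a $3$-cycle disjoint from $x$. Since $S$ has finite centralizer, $\PSU_3$ acts faithfully on $\mf a(x)$, and $G_2$ and $\sigma$ act trivially. Hence $g_2$ is trivial or regular of order $3$.

Suppose that $g_2=1$. The six $H$-conjugates of $\xi\in\Lie S$ sum to zero, so $(\xi,g_1\xi)=-|\xi|^2/5$. For the component $J$ of $\xi$ in $\mf g_2$ this reads $(J,g_1J)=-5|J|^2/7$. On $\mathbb R^7$ write $g_1=2P-1$, with $P$ a projection of rank $3$, and take standard generators with $\sum J_i^2=-12$. Then
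\[-60=-\tfrac57\textstyle\sum|J_i|^2=\sum(J_i,g_1J_i)=4\sum|PJ_iP|^2-60.\]
So the image of $P$ is isotropic for the three skew forms $J_i$. By a theorem of Mukai (see \cite[Section 5]{hitchin}), any such real subspace is stable under an icosahedral subgroup of $S$. This subgroup centralizes $H$.

Suppose that $g_2\neq1$. It is a symmetric unitary matrix, so we may take $g_2=\mathrm{diag}(1,\omega,\omega^2)$, and this is centralized by a tetrahedral subgroup of $S$. It suffices to show that there are fewer than $12$ choices for $g_1$. The group $\langle g_1g_2,\sigma\rangle$ is a quotient of the Euclidean triangle group $(2,3,6)$, so the half-turn $g_1$ inverts the translation $\sigma g_2\sigma g_2^{-1}$. Hence two choices for $g_1$ differ by an element of $C=C_{G_2}(\sigma g_2\sigma)$.

Under $G_2\times\PSU_3$ we have $\g^x=\mf g_2\oplus8\oplus8\oplus(7\otimes8)$. So the diagonal subalgebra $\mf t$ of $\mf{su}_3$ is central in $\g^{\langle x,g_2\rangle}$, and a subgroup $C_0$ of index at most $3$ in $C$ centralizes $\sigma\mf t$. Now $\mf t$ lies in the $5$-dimensional $S$-summand $\mf p$ of $\mf{su}_3$. The projection of $\sigma\mf p$ to $7\otimes8$ is non-zero, as otherwise $\sigma$ normalizes $G_2$ and $\Alt_5$ centralizes it. So $C_0$ fixes the image of $\mf t\otimes3$ or of $\mf t\otimes5$ under the non-zero $S$-map $5\otimes3\to7$ or $5\otimes5\to7$. On spherical harmonics these maps are the product and the Poisson bracket, and in both cases the image contains the harmonic parts of the six cubics $x_ix_j^2$, $i\neq j$. These span a hyperplane, so $C_0=1$ and $|C|\leq3$.

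Finally let $H=\PSU_4(2)$. The traces of elements of order at most $5$ (or the tables of \cite{litterick}) leave
\[\chi=2\cdot15_a+45+45^*+2\cdot64\quad\text{or}\quad\chi=5+5^*+10+10^*+2\cdot24+40+40^*+45+45^*,\]
where $15_a=\Lambda^2(6)$. In the first case the $3$-cycles $x$ of a subgroup $\Alt_6$ have trace $14$. The fixed spaces of $C_H(x)$ on $15_a$, $45$ and $64$ have dimensions $1$, $0$ and $0$, so the $H$-conjugates of $h_x$ span a module $\mf m\cong\Lambda^2(6)$. By Lemma \ref{l:span}, the bracket $\Lambda^2\mf m\to\g/\mf m$ vanishes on $\Lambda^2(\Lambda^2(5))$, and this generates $\Lambda^2\mf m=15_a+45+45^*$. So $\mf m$ is a subalgebra and $H$ is strongly imprimitive.

In the second case let $\ell=5$, with $\rb$ completely reducible. The non-projective composition factors are $1^2,23^2$, and $H^1(H,23)=k$, so self-duality gives $h^0\neq0$. A proper Levi subgroup in which $H$ is irreducible would have type $A_4$, $A_5$, $E_6$ or $E_7$, and so too many trivial factors. Hence $\rb$ is irreducible, and fixes a toral element with centralizer $A_4A_4$. Both natural modules are projective, so $\rho(H)\leq A_4A_4$ by (R4).
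\end{proof}

\begin{prop}\label{p:l35} In characteristic $0$ or at least $17$, $\G$ has one class of subgroups $H\cong\PSL_3(5)$. They are the complements in $5^3{:}\SL_3(5)$, they are self-normalizing, and both classes of embeddings are stable under field automorphisms.
\end{prop}
\begin{proof} Use the notation of Section \ref{s:l33}. Let $a,b\in\{-2,23\}$ be the traces of transvections and regular unipotent elements. Then $\dim\g^U=(248+44a+80b)/125$ is an integer at most $\dim\g^{E_1}=(248+24a)/25$, so $a=b=-2$ and $\g^U=0$. Thus $U$ is projectively irreducible in both factors of $C_\G(z)=A_4A_4$. An element of $T$ squaring $z$ interchanges the factors, so they contribute equally to $[x_{12},x_{23}]$. This determines $\rho|_U$ up to conjugacy. We also see that $|C_\G(U)|=5^3$, so $\rho|_B$ is unique up to conjugacy, and that $C_\G(E_i)=\mathbf T_i.5$ with $\mathbf T_i$ a maximal torus. Let $Y_i$ be the unique $T$-stable complement to $\langle z\rangle$ in $C_\G(U)\cap\mathbf T_{3-i}$. Then $C_\G(E_i)=\mathbf T_iY_i$.

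Let $\iota$ generate $Z(L_i)$. As $\iota^2$ inverts $E_i$, its trace on $\g$ is its trace on $\Lie\mathbf T_i$, so it inverts $\mathbf T_i$. Hence $\g$ is the sum of two dual, non-isomorphic modules of dimension $124$. The graph automorphism interchanges them and so is not induced by $\G$, as it would have trace $0$.

Two extensions of $\rho|_B$ to $P_i$ agree modulo $\mathbf T_i$, since $5\nmid|P_i:B|$. So they differ by a cocycle vanishing on $B$, with values in the group $\mathbf T_i^\iota$ of order $16$. The augmentation submodule of the permutation module on six points has an absolutely simple head of order $16$, so there are at most two extensions. One of them normalizes $Y_i$. Indeed, by the Frattini argument the normalizer of $Y_i$ in $\mathbf T_i[2]Y_iL_i$ is a complement to $\mathbf T_i[2]$ containing $B\cap L_i$, and we project $L_i$ onto it. A different extension does not lie in this complement.

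Thus $\rho$ is determined up to conjugacy by the set of $i$ for which $P_i$ normalizes $Y_i$. This set is not stable under the graph automorphism, so it is $\{1\}$ or $\{2\}$. Both occur for a complement in $5^3{:}\SL_3(5)$ \cite{CG}.
\end{proof}

\section{Consequences for maximal subgroups}

Let $H$ be a finite simple subgroup of $\G$ in characteristic $0$ or $p\geq17$, not of Lie type in characteristic $p$. By \cite[Theorems 0 and 1]{litterick}, either $H$ is strongly imprimitive, or it is ${}^2\!B_2(8)$, ${}^3\!D_4(2)$ or one of the groups treated above. The group ${}^2\!B_2(8)$ is always Lie primitive \cite{LS99}. A fixed-point-free ${}^3\!D_4(2)$ would have $\chi=52+196$, by degrees and traces of involutions, and this requires characteristic $3$ \cite[Proposition 1.2]{CST}.

\begin{proof}[Proof of Theorem \ref{thm:complex}] By \cite{borovik,CLSS,LS90}, a finite maximal subgroup is one of the three named Lie primitive groups, or is $N_\G(H)$ with $H$ simple and $C_\G(H)=1$. Sections \ref{s:l33}--\ref{s:rest} leave only the groups in Table \ref{t:main}. These are Lie primitive by Lemma \ref{l:prim}; note that $\PGL_2(13)$ does not lie in $G_2F_4$, having no faithful representation of degree $7$. Orders and the subgroup structure of $\PSL_2(r)$, $\SL_5(2)$ and $\SL_3(5)$ show that there are no inclusions between the groups in the theorem, so all are maximal.
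\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}] Now let $\G$ have characteristic $p$, with $E_8(q)=\G^F$. By \cite{borovik,LS90}, $M$ is almost simple, and its socle $H$ is not strongly imprimitive. In particular $H$ is $\G$-irreducible and fixed-point-free. By \cite{cravenmedium}, in characteristic at least $5$ the only such socles of Lie type in characteristic $p$ are the groups $\PSL_2(p^a)$, and Proposition \ref{p:defining} excludes these.

The finite group $C_\G(H)$ has no non-trivial $F$-fixed points, so is soluble \cite{rowley}. If it were non-trivial, it would have a non-trivial characteristic elementary abelian subgroup $E$, and $H\leq C_\G(E)^\circ$ would be strongly imprimitive. Hence $C_\G(H)=1$.

If $p\nmid|H|$ then reduction is a bijection on classes of embeddings, which preserves centralizers and is compatible with $\mathrm{Aut}(H)$ and with Frobenius \cite[Appendix 1]{GR98}. The other cases are $\PSL_2(16)$ with $p=17$, and $\PSL_2(61)$, $\PSL_2(32)$ and $\PSL_3(5)$ with $p=31$. In the first two the embedding lifts to characteristic $0$, by Lemmas \ref{l:unip} and \ref{l:tate}. For $\PSL_2(16)$ we saw that the reduction then lies in $D_8$, a contradiction. For $\PSL_2(61)$ all composition factors have degree $62$. For $\PSL_2(32)$ they all have degree $31$, because a subgroup $2^5$ whose involutions are conjugate has trace $-8$ on them \cite{CG}. In these two cases the module is projective, so reduction is again a bijection. Proposition \ref{p:l35} covers $\PSL_3(5)$.

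Hence $M_0=N_\G(H)$ is $\PSL_3(5)$ or is in Table \ref{t:main}, and it is Lie primitive as before. By the Lang--Steinberg theorem, a class of embeddings with trivial centralizer has a member in $\G^F$ exactly when it is $F$-stable. Such members then form one $\G^F$-class, and their normalizers lie in $\G^F$. So $M_0$ lies in $\G^F$ and in no proper subfield subgroup exactly when $\mathbb F_q$ is the residue field of $K$, and field automorphisms act on its class through $K_0$.

For this $q$, any proper overgroup of $M_0$ in $\G^F$ is Lie primitive, so lies in one of the groups already listed. The only possible inclusion is $\PSL_3(5)<5^3{:}\SL_3(5)$. The larger group lies in $E_8(p)$ exactly when $p\equiv\pm1\bmod5$ \cite{CLSS}, and the theorem follows.
\end{proof}

\end{document}
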